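\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\Q{\mathbb Q}
\def\P{\mathbb P}\def\E{\mathbb E}\def\bE{\mathbf E}
\def\1{\mathbf 1}\def\V{\mathcal V}\def\C{\mathcal C}
\def\o{\omega}\def\eps{\varepsilon}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{Einstein relation without reversibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Einstein relation for locally mixing Markov dynamics in a random environment with finite range of dependence. The dynamics need not be reversible, the noise may be degenerate, and the particle may have internal degrees of freedom. Reversibility is replaced by the hypothesis of Einstein's own argument: under a constant force, the Boltzmann distribution is invariant. We show that every non-zero force produces a non-zero velocity, that the velocity is differentiable at zero force, that the symmetric part of the mobility is the diffusion matrix, and that the Onsager--Casimir relations hold. This settles the Einstein relation for the Langevin equation with inertia in a bounded random potential, in every dimension, also in the presence of a random magnetic field or of a heat bath with memory.
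\end{abstract}

\section{Introduction}

A particle in a disordered medium at thermal equilibrium spreads diffusively. When pulled by a constant force $F$, it acquires a velocity $\ell(F)$. The Einstein relation predicts that the {\it mobility}, which is the derivative of $\ell$ at $0$, equals the diffusion matrix when the temperature is one. The difficulty lies in the order of the limits. Time goes to infinity first, and the medium that the driven particle then sees is not known explicitly.

Lebowitz and Rost \cite{LR} proved a weaker statement, in which the force vanishes as time grows. Perturbation theory gives the full statement when the environment seen from the particle has a spectral gap \cite{KO}, which fails in a static random medium. Gantert, Mathieu and Piatnitski \cite{GMP} proved it for reversible, uniformly elliptic diffusions in an environment with finite range of dependence. They combined parabolic estimates with a version of Shen's regeneration times \cite{Sh} on the scale $|F|^{-1}$. Their result was carried over to random conductances in \cite{GGN}, extended to steady states in \cite{MP}, and made quantitative in \cite{BX}. Guo \cite{Guo} treated balanced walks, which are martingales.

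Apart from the last one, these results on static media use the self-adjointness of the generator. Without it the relation can fail \cite{Lo}. Yet the basic physical model of Brownian motion, the Langevin equation
\begin{equation}\label{langevin}
dq=v\,dt,\qquad dv=\big(F-\nabla U(q)-\Gamma(q)v\big)\,dt+\big(\Gamma+\Gamma^T\big)^{1/2}(q)\,dB,
\end{equation}
is neither self-adjoint nor elliptic. If the matrix $\Gamma$ has an antisymmetric part, that is, a magnetic field, then it is not reversible even up to a change of sign of $v$. For scalar friction, the central limit theorem in a random potential is due to Papanicolaou and Varadhan \cite{PV}, and the Einstein relation in a periodic potential to Rodenhausen \cite{Ro}. To our knowledge, the Einstein relation for (\ref{langevin}) in a random potential was open, as was the existence of $\ell(F)$.

Einstein's argument \cite{Ei} does not use reversibility. It balances drift against diffusion in the barometric distribution $e^{F\cdot x}$. In this paper we show that the invariance of this distribution, together with uniform local mixing, is enough for a proof. The theorem contains that of \cite{GMP} for smooth coefficients, and it applies to (\ref{langevin}). Like \cite{GMP}, it needs uniform bounds on the medium and gives no rate of convergence.

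The model and the results are in Section \ref{s:model}. In Section \ref{s:lattice} we extract from the dynamics a walk on $\Z^d$ whose invariant measure is exactly $e^{F\cdot x}$. Section \ref{s:renewal} proves the law of large numbers. The main step is in Section \ref{s:apriori}: resampling the medium near a site changes the occupation density of that site by only $O(|F|)$, uniformly in time. It follows that the driven particle sees almost the equilibrium environment, and no analysis on the scale $|F|^{-1}$ is needed. Section \ref{s:corr} treats the unforced walk, Section \ref{s:proof} proves the theorem, and Section \ref{s:appl} checks its hypotheses in examples.

Several ideas are borrowed. The extraction of the walk is Nummelin's splitting \cite{Nu}. The regeneration argument follows \cite{SZ,Sh}, with the forced steps of \cite{CZ}. Deducing the Einstein relation from an energy estimate and the continuity of the steady state is the strategy of \cite{MP}. Estimating the effect of a local resampling with a Green function is familiar from \cite{GO}. Section \ref{s:corr} adapts \cite{KV} and the treatment of divergence-free drifts in \cite{Oe,KT}.

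\section{Model and statement of the theorem}\label{s:model}

\subsection{Markov dynamics in a random environment}

Let $d\ge1$. An environment is a family $\o=(\o_x)_{x\in\Z^d}$ with values in a standard Borel space. It ranges over a Borel set that is invariant under the shifts $\theta_x$. We write $\Q$ for its law, $\bE$ for the expectation under $\Q$, and $B(x,r)$ for closed balls.

\medskip\noindent
{\bf Assumption 1 (finite range).} $\Q$ is shift invariant. There is $R$ such that the restrictions of $\o$ to any two sets at distance larger than $R$ are independent.

\medskip
The particle is a Markov chain $(X_n,V_n)$ on $\Z^d\times\V$, where $\V$ is a standard Borel space of internal states. A process in continuous space and time is observed at integer times. In that case $X_n$ is the unit cell containing the particle, and $V_n$ records the position in the cell, the velocity, and any other variables.

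The transition kernel $P=P^{F,\o}$ depends on a force $F\in\R^d$ with $|F|\le F_0$, where $F_0>0$ is arbitrary. All objects below are measurable in $\o$ and covariant under translations. All constants are independent of $\o$ and $F$.

\medskip\noindent
{\bf Assumption 2 (locality).} $P=\sum_{r\ge1}K_r$, where the non-negative measure $K_r((x,v),\cdot)$ is carried by $B(x,r)\times\V$ and depends only on $\o$ in $B(x,r)$.

\medskip
We call $r$ the {\it radius} of the step. It bounds the region explored in one unit of time.

\medskip\noindent
{\bf Assumption 3 (Boltzmann distribution).} There are an integer $r_0$ and finite measures $m_x=m_x^{F,\o}$ on $\V$, depending only on $\o$ in $B(x,r_0)$, such that
$$\mu(\{x\}\times dv)=e^{F\cdot x}\,m_x(dv)$$
is invariant under $P^{F,\o}$.

\medskip\noindent
{\bf Assumption 4 (local mixing).} There are a function $W:\V\to[1,\infty)$, a set $\C\subset\V$ and constants $a,\delta,C_0>0$, $\vartheta<1$ such that
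\begin{equation}\label{lyap}
PW\le\vartheta W+C_0\1_\C,\qquad \sum_re^{ar}K_rW\le C_0W,\qquad m_x(W)\le C_0,
\end{equation}
and, whenever $v\in\C$ and $|y-x|\le1$,
\begin{equation}\label{minor}
m_y(\C)\ge\delta,\qquad K_{r_0}\big((x,v),\{y\}\times\cdot\,\big)\ge\delta\,m_y(\,\cdot\,\cap\C).
\end{equation}

\noindent
{\bf Assumption 5 (response in one step).} The maps $F\mapsto (K_r)_{r\geq1}$ and $F\mapsto m$ are differentiable at $0$ for the norms
$$\sup_{\o,x,v}\ \frac1{W(v)}\sum_re^{ar}\,(|K_r|W)(x,v)\qquad\hbox{and}\qquad\sup_{\o,x}\ |m_x|(W).$$

We fix an arbitrary initial state. The {\it annealed} law $\P^F$ is the law of the chain averaged over $\o$.

\subsection{Effective drift and effective diffusivity}

The existence of the two transport coefficients is part of our result.

\begin{proposition}\label{p:lln}
For $0<|F|\le F_0$ there is a deterministic vector $\ell(F)$ such that $X_n/n\to\ell(F)$ $\P^F$-almost surely. Moreover $F\cdot\ell(F)\ge c|F|^2$ with $c>0$.
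\end{proposition}

\begin{proposition}\label{p:clt}
Under $\P^0$, the law of $X_n/\sqrt n$ converges to a centered Gaussian law whose covariance $\Sigma$ is positive definite.
\end{proposition}

Neither $\ell(F)$ nor $\Sigma$ depends on the initial state. We set $\ell(0)=0$. The diffusion matrix is $\Sigma/2$.

\subsection{The Einstein relation}

\begin{definition}
A family $\hat P^{F,\o}$ is a {\rm time reversal} of $P^{F,\o}$ if it satisfies Assumptions 2--5 with the same $m$ and $\C$, and if there is an involution $J$ of $\V$, preserving $\C$ and every $m_x$, such that
$$\int\phi\,P\psi\,d\mu=\int(\psi\circ J)\,\hat P(\phi\circ J)\,d\mu\qquad\hbox{for all }\phi,\psi\ge0 .$$
\end{definition}

\begin{theorem}\label{main}
Under Assumptions 1--5, the function $\ell$ is differentiable at $0$. Its derivative $M$ satisfies
\begin{equation}\label{einstein}
M+M^T=\Sigma .
\end{equation}
If $\hat P$ is a time reversal of $P$, then the mobility of $\hat P$ is $M^T$. In particular, if $P$ is its own time reversal, then $M=\Sigma/2$.
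\end{theorem}

The antisymmetric part of $M$ is the Hall mobility. It need not vanish: in (\ref{langevin}) with $U=0$ and constant $\Gamma$, one has $M=\Gamma^{-1}$.

\begin{corollary}\label{c:lang}
Let $(U,\Gamma)$ be a smooth stationary random field on $\R^d$ with finite range of dependence. Suppose that $|U|,|\nabla U|,|\Gamma|\le\kappa^{-1}$ and $v\cdot\Gamma v\ge\kappa|v|^2$ for some $\kappa>0$. Then the solution of (\ref{langevin}) has the following properties.
\begin{itemize}
\item[(i)] For every $F\ne0$, almost surely $q_t/t\to\ell(F)$, with $\ell(F)$ deterministic and $F\cdot\ell(F)>0$.
\item[(ii)] For $F=0$, the annealed law of $q_t/\sqrt t$ converges to $\mathcal N(0,\Sigma)$.
\item[(iii)] $\ell(F)=MF+o(|F|)$ with $M+M^T=\Sigma$. Replacing $\Gamma$ by $\Gamma^T$ replaces $M$ by $M^T$. Thus $M=\Sigma/2$ when there is no magnetic field.
\end{itemize}
\end{corollary}

\section{A walk on the lattice}\label{s:lattice}

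The purpose of this section is to remove the internal state. Put $\delta_1=\delta^3/2$ and
$$s_x=\frac{\delta_1\1_{\{x\}\times\C}}{m_x(\C)},\qquad \nu_x=\frac{\mu(\,\cdot\,\cap(\{x\}\times\C))}{\mu(\{x\}\times\C)},\qquad A(z,\cdot)=\sum_xs_x(z)\,\nu_x .$$
By (\ref{minor}), $A\le\frac12K_{r_0}$. We may therefore regard some of the steps of radius $r_0$ as being drawn from $A$. We call these steps {\it marked}. After a marked step at $x$ the state has law $\nu_x$, whatever the past.

Let $T_0<T_1<\dots$ be the times at which marked steps end, and let $Y_k=X_{T_k}$. Let $\rho_k$ be $r_0$ plus the sum of the radii of the steps between $T_k$ and $T_{k+1}$. For fixed $\o$, the process $Y$ is a Markov chain. We denote by $p^F(x,y,t,\rho)$ the probability that $(Y_{k+1},T_{k+1}-T_k,\rho_k)=(y,t,\rho)$ given $Y_k=x$, and by $p^F(x,y)$ its sum over $t$ and $\rho$.

\begin{proposition}\label{p:walk}
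All $T_k$ are finite, and there are $a_1,\delta_2>0$ with the following properties.
\begin{itemize}
\item[(i)] $p^F(x,y,t,\rho)$ depends only on $\o$ in $B(x,\rho)$, and it vanishes if $|y-x|>\rho$.
\item[(ii)] $p^F$ is bounded, and differentiable at $F=0$, for the norm
$$\sup_{\o,x}\sum_{y,t,\rho}e^{a_1(t+\rho)}|p(x,y,t,\rho)| .$$
\item[(iii)] $p^F(x,y,2,3r_0)\ge\delta_2$ if $|y-x|\le1$.
\item[(iv)] $\sum_xe^{F\cdot(x-y)}p^F(x,y)\le1$, with equality if $|F|<a_1$.
\item[(v)] For a time reversal, with the same choice of $\delta_1$, we have $e^{F\cdot x}p^F(x,y)=e^{F\cdot y}\hat p^F(y,x)$. This also holds for each fixed duration $t$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\tilde P=P-A=\sum_r\tilde K_r$, where $A$ is subtracted from $K_{r_0}$. A step from $x$ to $y$ of duration $n+1$ has probability $\nu_x\tilde P^ns_y$. Decomposing according to the radii gives (i). Taking $n=1$ and using (\ref{minor}) gives (iii) with $\delta_2=\delta\delta_1/2$.

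From a state in $\C$, a marked step has probability at least $\delta_1/C_0$. With $L=C_0^2/\delta_1$ and $W_1=W+L$, (\ref{lyap}) yields
$$\tilde PW_1\le\vartheta W+L\le\frac{\vartheta+L}{1+L}\,W_1 .$$
We also have $\sum_re^{ar}\tilde K_rW_1\le CW_1$. By H\"older's inequality there are $a_1\in(0,a)$ and $\vartheta_1<1$ such that
\begin{equation}\label{contr}
\sum_re^{a_1(1+r)}\tilde K_rW_1\le\vartheta_1W_1 .
\end{equation}
Hence the $T_k$ are finite. Moreover, the series $\sum_n\tilde P^n$ converges geometrically in the Banach algebra of kernels indexed by duration and total radius, with weights $e^{a_1(t+r)}$ and $W_1$. Since $\tilde P$, $s_y$ and $\nu_x$ are differentiable at $F=0$, (ii) follows.

Observe that $s_x\mu=\delta_1e^{F\cdot x}\nu_x$. Iterating $\mu=\mu A+\mu\tilde P$ and integrating $s_y$, we get
$$\delta_1e^{F\cdot y}=\delta_1\sum_xe^{F\cdot x}\sum_{n<N}\nu_x\tilde P^ns_y+\mu\tilde P^Ns_y .$$
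By (\ref{contr}), the last term is at most $C\vartheta_1^N\sum_xe^{F\cdot x-a_1|x-y|}$. This proves (iv).

Finally, $e^{F\cdot x}\nu_x\tilde P^ns_y=\delta_1^{-1}\int s_x\tilde P^ns_y\,d\mu$. The functions $s_x$ are $J$-invariant and $A$ is symmetric in $L^2(\mu)$. This proves (v).
\end{proof}

From now on, unless stated otherwise, $\P^F$ is the annealed law of this walk started from $Y_0=0$, $T_0=0$.

\section{Renewal structure}\label{s:renewal}

In this section $F\neq0$ is fixed. We prove Proposition \ref{p:lln}. The Boltzmann distribution gives ballisticity directly.

\begin{lemma}\label{l:ball}
$\E^F[e^{-F\cdot Y_k/2}]\le e^{-c|F|^2k}$, where $c>0$ does not depend on $F$.
\end{lemma}

\begin{proof}
Choose a unit vector $e\in\Z^d$ with $F\cdot e\ge|F|/\sqrt d$, and put $s=e^{-F\cdot e/2}$. The left-hand side equals $\bE[S^k1]$, where
$$S\phi(\o)=\sum_yp^F(0,y)e^{-F\cdot y/2}\phi(\theta_y\o).$$
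Write $p^F(x,y)=\delta_2\1_{y=x}+\delta_2\1_{y=x+e}+\tilde p(x,y)$. Then $\tilde p\ge0$, $\sum_y\tilde p(0,y)=1-2\delta_2$, and $\sum_xe^{F\cdot x}\tilde p(x,0)\le1-\delta_2-\delta_2s^2$ by Proposition \ref{p:walk}(iv). By the Cauchy--Schwarz inequality and stationarity, the norm of $S$ on $L^2(\Q)$ is at most
$$\delta_2(1+s)+\sqrt{(1-2\delta_2)(1-\delta_2-\delta_2s^2)}\le1-\tfrac12\delta_2(1-s)^2 .\qedhere$$
\end{proof}

Let $h(x)=F\cdot x/|F|$. By the Borel--Cantelli lemma,
\begin{equation}\label{trans}
\liminf_k h(Y_k)/k\ge c|F|\quad\hbox{and}\quad\rho_k=O(\log k)\qquad\hbox{almost surely.}
\end{equation}

By Proposition \ref{p:walk}(iii), we can construct the walk as follows. With probability $\delta_2$, independently of the past and of $\o$, a step is {\it forced}: it has displacement $e$, duration $2$ and $\rho=3r_0$. Otherwise it is drawn from the remaining part of $p^F$. An unforced step $j$ {\it explores} $B(Y_j,\rho_j)$. A forced step explores nothing.

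Fix $L>0$. Call a time $k$ {\it safe} if the steps $j\ge k$ explore only $\{h>h(Y_k)-L\}$. Call it {\it fresh} if $h(Y_k)=\max_{j\le k}h(Y_j)$ and the steps $j<k$ explore only $\{h<h(Y_k)-L-R\}$. By (\ref{trans}), we can choose $L$ so that $\beta=\P^F[0\hbox{ is safe}]>0$.

The two half-spaces just mentioned carry independent environments. Hence, under $\P^F$ and given the path up to a fresh time $k$, this time is safe with probability $\beta$. If it is safe, then the subsequent increments have law $\P^F[\,\cdot\,|\,0\hbox{ is safe}]$.

Call $k$ a {\it regeneration time} if it is fresh and safe. On this event, the earlier regeneration times are determined by the path up to time $k$, and the later ones are those of the shifted path. So the blocks between successive regeneration times are independent and identically distributed.

\begin{lemma}
Almost surely there are infinitely many regeneration times. The number of steps in a block has finite mean.
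\end{lemma}

\begin{proof}
Let $H_k=\max_{j<k}(h(Y_j)+\rho_j)$, so that $H_k\ge h(Y_j)$ for $j\le k$. Call $k$ {\it exposed} if $H_k-h(Y_k)\le D$. Then
$$H_{k+1}-H_k\le D\,\1_{\{k\ {\rm exposed}\}}+(\rho_k-D)_+ .$$
By Proposition \ref{p:walk}(ii) and the law of large numbers for martingales, the averages of $(\rho_k-D)_+$ are eventually at most $Ce^{-a_1D/2}$. Choose $D$ large. Then (\ref{trans}) shows that the exposed times have lower density at least a positive constant.

Fix $N$ with $Nh(e)>D+L+R$. If an exposed time $k$ is followed by $N$ forced steps, then $k+N$ is fresh. By the law of large numbers for martingales again, the fresh times have lower density at least a positive constant.

Each fresh time is safe with conditional probability $\beta$. By L\'evy's zero-one law, there are almost surely arbitrarily large regeneration times. By Fatou's lemma, the expected number of them before time $k$ grows linearly in $k$. The elementary renewal theorem gives the finite mean.
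\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lln}]
Almost surely, $T_k+\sum_{j<k}\rho_j\le Ck$ for large $k$. By the converse of the law of large numbers, the sums of the durations and of the $\rho_j$ over a block are therefore integrable. So there are deterministic limits
\begin{equation}\label{limits}
Y_k/k\to\bar b(F),\qquad T_k/k\to\bar\tau(F)\in[1,C].
\end{equation}
They hold almost surely, and in $L^1$ by uniform integrability. For almost every $\o$, they hold from every starting site. Since $|X_n-Y_k|\le\rho_k$ for $T_k\le n<T_{k+1}$, we get $\ell(F)=\bar b(F)/\bar\tau(F)$. The lower bound follows from (\ref{trans}).
\end{proof}

\section{A priori estimates}\label{s:apriori}

From now on $|F|\le a_1/8$, and $F$ is so small that
$$|p^F-p^0|(x,y)\le C|F|e^{-a_1|y-x|}.$$
In this section we write $p$ for $p^F$ and $p_k$ for its $k$-step kernel. For $\alpha\in(0,1)$, define
$$f_k(y)=\sum_xp_k(x,y),\qquad f(y)=\sum_{k\ge0}\alpha(1-\alpha)^kf_k(y).$$
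These are stationary fields with mean one, and $f_k\le C^k$. The variable $f_k(0)$ is the density of the law of $\theta_{Y_k}\o$ with respect to $\Q$. Writing $(fp)(y)=\sum_xf(x)p(x,y)$, we have
\begin{equation}\label{res}
f=\alpha+(1-\alpha)fp .
\end{equation}

For a covariant kernel $G$, put $\av G=\bE\sum_yG(0,y)$. By stationarity, $\av G=\bE\sum_xG(x,0)$. For a function $\xi$ on $\Z^d$, put $\nabla\xi(x,y)=\xi(y)-\xi(x)$.

\begin{proposition}\label{p:cont}
For every $n$ there is $C_n$, independent of $F$ and $\alpha$, such that
$$\big|\bE[f(0)\phi]-\bE[\phi]\big|\le C_n|F|\,\|\phi\|_\infty$$
for every bounded function $\phi$ of the environment in $B(0,n)$.
\end{proposition}

We first prove two lemmas.

\begin{lemma}\label{l:fisher}
$\|\sqrt{f(y)}-\sqrt{f(0)}\|_{L^2(\Q)}\le C|F||y|$ and $\bE|f(y)-f(0)|\le C|F||y|$.
\end{lemma}

\begin{proof}
We have $f\ge\alpha$. By convexity and $f_k\le C^k$, the variable $f(0)\log f(0)$ is integrable. By (\ref{res}), $fp-f=\frac\alpha{1-\alpha}(f-1)$, which has the sign of $\log f$. Put $I=\av{p\,(\nabla\sqrt f)^2}<\infty$. Using $\log t\le2(\sqrt t-1)$, we obtain
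$$0\le\bE\big[(fp-f)(0)\log f(0)\big]=\bE\sum_yp(0,y)f(0)\log\frac{f(y)}{f(0)}\le-I+\av{p\,\nabla f}.$$
The kernel $p^0$ is doubly stochastic, so $\av{p^0\nabla f}=0$. Thus
$$I\le\av{(p-p^0)\nabla f}\le C|F|\sum_ye^{-a_1|y|}\,\bE|f(y)-f(0)| .$$
By the Cauchy--Schwarz inequality, Proposition \ref{p:walk}(iii) and stationarity,
$$\bE|f(y)-f(0)|\le2\|\sqrt{f(y)}-\sqrt{f(0)}\|_2\le C|y|\sqrt I .$$
Hence $I\le C|F|\sqrt I$, and the lemma follows.
\end{proof}

Let $g(y)=\sum_k(1-\alpha)^kp_k(y,0)$. In dimensions one and two, $g$ is not bounded uniformly in $F$ and $\alpha$. Its increments are.

\begin{lemma}\label{l:green}
For every $\o$ and $y$, we have $0\le g(0)-g(y)\le C|y|e^{|F||y|}$.
\end{lemma}

\begin{proof}
Fix $y\ne0$. Let $\gamma$ be defined like $g$, for the walk killed when it hits $y$. By the strong Markov property, $g(y)\le g(0)\le\gamma(0)+g(y)$.

The measure $e^{F\cdot x}$ is invariant for $p$. So $p$ is a contraction of $\ell^2(e^{F\cdot x})$, and $\gamma$ belongs to this space. We have $\gamma(y)=0$, and $\gamma=\1_{\{0\}}+(1-\alpha)p\gamma$ away from $y$. Therefore
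$$\frac12\sum_{x,x'}e^{F\cdot x}p(x,x')\big(\gamma(x')-\gamma(x)\big)^2=\sum_xe^{F\cdot x}\gamma(x)(\gamma-p\gamma)(x)\le\gamma(0).$$
Join $0$ to $y$ by a shortest nearest-neighbor path, on which $p\ge\delta_2$. The Cauchy--Schwarz inequality along this path gives $\gamma(0)^2\le C|y|e^{|F||y|}\gamma(0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:cont}]
Let $\o'$ agree with $\o$ outside $B(0,n+R)$. Inside this ball, draw $\o'$ from the conditional law given the outside, conditionally independently of $\o$. Then $\o'$ has law $\Q$, and by Assumption 1 it is independent of $\phi(\o)$. Marking the objects built from $\o'$ with a prime, we have $\bE[f'(0)\phi(\o)]=\bE[\phi]$. It thus suffices to show that $\bE|f(0)-f'(0)|\le C_n|F|$.

Let $\Delta=p-p'$. By Proposition \ref{p:walk}(i) and (ii),
\begin{equation}\label{envelope}
|\Delta(x,y)|\le C_ne^{-a_1(|x|+|y-x|)/2}.
\end{equation}
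Summing the identity $f_k-f'_k=\sum_{j<k}f'_j\,\Delta\,p_{k-1-j}$ over $k$ gives
$$f(0)-f'(0)=(1-\alpha)\sum_{x,y}f'(x)\Delta(x,y)g(y).$$
The series converges absolutely almost surely, since $g\le1/\alpha$.

There are two cancellations. Conservation of mass gives $\sum_y\Delta(x,y)=0$. The invariance of $e^{F\cdot x}$ in both environments gives $\sum_xe^{F\cdot(x-y)}\Delta(x,y)=0$. Hence
$$f(0)-f'(0)=(1-\alpha)\sum_{x,y}\big(f'(x)-e^{F\cdot(x-y)}f'(y)\big)\,\Delta(x,y)\,\big(g(y)-g(0)\big).$$
The last two factors have the deterministic bounds (\ref{envelope}) and Lemma \ref{l:green}. By Lemma \ref{l:fisher}, the first has $L^1$ norm at most $C|F||x-y|e^{|F||x-y|}$. Since $|F|\le a_1/8$, the sum of the resulting bounds is at most $C_n|F|$.
\end{proof}

Call a function of $\o$ {\it local} if it is bounded and depends on finitely many sites. Call it {\it quasi-local} if it is a uniform limit of local functions. Proposition \ref{p:cont} implies that, uniformly in $\alpha$,
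\begin{equation}\label{cont}
\lim_{F\to0}\bE[f(0)\phi]=\bE[\phi]\qquad\hbox{for every quasi-local }\phi .
\end{equation}

\section{Correctors and effective diffusivity}\label{s:corr}

In the rest of the paper $p=p^0$, and $\dot p(x,y)\in\R^d$ is the gradient of $p^F(x,y)$ at $F=0$. Both kernels are quasi-local and are bounded by $Ce^{-a_1|y-x|}$. Inside $\av\cdot$, the letter $y$ stands for the kernel $y-x$.

\subsection{Consequences of the Boltzmann distribution}

The drifts of the walk and of the reversed walk are
$$b(x)=\sum_yp(x,y)(y-x),\qquad b^*(y)=\sum_xp(x,y)(x-y).$$
We differentiate $\sum_yp^F(x,y)=1$ and the equality in Proposition \ref{p:walk}(iv). This gives
\begin{equation}\label{first}
\sum_y\dot p(x,y)=0,\qquad \sum_x\dot p(x,y)=-b^*(y).
\end{equation}
So the kernel $j(x,y)=\dot p(x,y)-p(x,y)(y-x)$ satisfies $\sum_xj(x,y)=0$ and $\sum_yj(x,y)=-b(x)$. In other words, the drift is a divergence:
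\begin{equation}\label{div}
\sum_xb(x)G(x)=\sum_{x,y}j(x,y)\nabla G(x,y),\qquad \bE[b(0)\phi(0)]=\av{j\,\nabla\phi}.
\end{equation}
Here $G$ is finitely supported and $\phi$ is an integrable stationary field.

Proposition \ref{p:walk}(iv) also gives $\av{p^F(e^{-F\cdot y}-1)}=0$. Expanding to second order in $F$, we obtain
\begin{equation}\label{second}
\av{(u\cdot\dot p)(u\cdot y)}=\tfrac12\av{p\,(u\cdot y)^2}\qquad\hbox{for all }u\in\R^d .
\end{equation}

\subsection{The corrector}

A {\it cocycle} is a random function $\xi$ on $\Z^d$ such that $\xi(0)=0$, $\xi(y)\in L^2(\Q)$, and $\nabla\xi$ is covariant. Cocycles form a Hilbert space for the norm $\av{p(\nabla\xi)^2}^{1/2}$. This norm is equivalent to $\sum_{|e|=1}\|\xi(e)\|_2$. A cocycle is {\it centered} if $\bE\,\xi(y)=0$ for all $y$. In that case $\|\xi(y)\|_2=o(|y|)$, by the mean ergodic theorem in each coordinate direction.

Let $\Pi\phi=\sum_yp(0,y)\,\phi\circ\theta_y$. This is a Markov operator that preserves $\Q$. It is ergodic, by Proposition \ref{p:walk}(iii). Its adjoint is $\Pi^*\phi=\sum_xp(x,0)\,\phi\circ\theta_x$. We identify $\phi\in L^2(\Q)$ with the stationary field $\phi(x)=\phi\circ\theta_x$, and $b,b^*$ with their values at $0$.

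\begin{lemma}\label{l:corr}
For every $u\in\R^d$ there is a unique centered cocycle $\xi_u$ such that
\begin{equation}\label{cell}
\sum_xp(x,0)\,\xi_u(x)=u\cdot b^* .
\end{equation}
It satisfies
\begin{equation}\label{energy}
\av{(u\cdot\dot p)\nabla\xi_u}=\tfrac12\av{p\,(\nabla\xi_u)^2}.
\end{equation}
Moreover, let $\phi_\eps=-(\eps+I-\Pi^*)^{-1}(u\cdot b^*)$. Then $\phi_\eps(\cdot)-\phi_\eps(0)\to\xi_u$ in norm, and $\eps\|\phi_\eps\|_2^2\to0$, as $\eps\to0$.
\end{lemma}

\begin{proof}
We first prove (\ref{energy}) for an arbitrary centered solution $\xi$. By (\ref{first}), equation (\ref{cell}) says that
$$\sum_xp(x,y)(\xi(x)-\xi(y))+\sum_xu\cdot\dot p(x,y)=0\qquad\hbox{for all }y.$$
Let $\zeta(x)=\zeta_0(x/n)$, where $\zeta_0\ge0$ is smooth, compactly supported and non-zero. Multiply the equation by $\xi(y)\zeta(y)$ and sum over $y$. As $p$ is doubly stochastic and $\sum_y\dot p(x,y)=0$, the result is
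$$\sum_{x,y}\zeta(y)\Big[\tfrac12p\,(\nabla\xi)^2-(u\cdot\dot p)\nabla\xi\Big]=\sum_{x,y}\xi(x)(u\cdot\dot p)\nabla\zeta+\frac12\sum_{x,y}\xi(x)^2p\,\nabla\zeta ,$$
where all kernels are evaluated at $(x,y)$. The expectation of the left-hand side is $\sum_y\zeta(y)$ times $\frac12\av{p(\nabla\xi)^2}-\av{(u\cdot\dot p)\nabla\xi}$. So it is enough to show that the right-hand side is $o(n^d)$ in $L^1$.

Only pairs with $x$ or $y$ in the support of $\zeta$ contribute. For these, $\|\xi(x)\|_2\le o(n)+C|y-x|$, and the kernels decay exponentially in $|y-x|$. As $|\nabla\zeta|\le C|y-x|/n$, the first sum is $o(n^d)$.

In the second sum, we replace $\nabla\zeta(x,y)$ by $(y-x)\cdot D\zeta(x)$, where $D\zeta$ is the usual gradient. The Taylor remainder is at most $C|y-x|^2/n^2$, so the error is $o(n^d)$. What is left is $\frac12\sum_xb(x)\cdot G(x)$, with $G=\xi^2D\zeta$. This is $o(n^d)$ by (\ref{div}), since $\bE|G(y)-G(x)|\le o(1)(1+|y-x|)^3$. This proves (\ref{energy}).

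The difference of two solutions is a solution with $u=0$. By (\ref{energy}) it vanishes, which gives uniqueness.

For existence, test the equation of $\phi_\eps$ against $\phi_\eps$ and use (\ref{first}):
\begin{equation}\label{test}
\eps\|\phi_\eps\|_2^2+\tfrac12\av{p\,(\nabla\phi_\eps)^2}=\av{(u\cdot\dot p)\nabla\phi_\eps}.
\end{equation}
So the centered cocycles $\phi_\eps(\cdot)-\phi_\eps(0)$ are bounded, and $\eps\phi_\eps\to0$. Every weak limit point solves (\ref{cell}), so they converge weakly to $\xi_u$. By (\ref{energy}), the right-hand side of (\ref{test}) tends to $\frac12\av{p(\nabla\xi_u)^2}$. This forces convergence in norm and $\eps\|\phi_\eps\|_2^2\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{p:clt}}

Put $\o_k=\theta_{Y_k}\o$. This is a stationary ergodic chain, so $T_k/k$ tends to $\bar\tau(0):=\bE\sum_{y,t,\rho}t\,p(0,y,t,\rho)$. We shall prove that
\begin{equation}\label{sigma}
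u\cdot\Sigma u=\frac{\sigma^2(u)}{\bar\tau(0)},\qquad\hbox{where }\ \sigma^2(u)=\av{p\,(u\cdot y-\nabla\xi_u)^2}.
\end{equation}
Since $\xi_u$ is centered, $\sigma^2(u)\ge\delta_2|u|^2$.

\medskip\noindent
{\it Step 1: the lattice walk.} Let $Y^*$ be the walk that jumps from $y$ to $x$ with probability $p(x,y)$. By stationarity, $Y^*_k$ and $-Y_k$ have the same annealed law. By (\ref{cell}), $u\cdot Y_k^*-\xi_u(Y^*_k)$ is a martingale. Its increments are stationary and ergodic, with variance $\sigma^2(u)$.

Let $\eta_\eps=\xi_u-\phi_\eps+\phi_\eps(0)$. The increments of $\eta_\eps(Y^*_k)$ have conditional mean $-\eps\phi_\eps(Y_k^*)$. Therefore
$$\|\xi_u(Y_k^*)\|_2\le\sqrt k\,\av{p(\nabla\eta_\eps)^2}^{1/2}+(k\eps+2)\|\phi_\eps\|_2 .$$
For $\eps=1/k$ this is $o(\sqrt k)$, by Lemma \ref{l:corr}. The martingale central limit theorem now shows that $u\cdot Y_k/\sqrt k$ converges in law to $\mathcal N(0,\sigma^2(u))$.

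\medskip\noindent
{\it Step 2: a maximal inequality.} We use a forward--backward decomposition, as in \cite{Wu}. By (\ref{div}) and the Riesz theorem, there is a cocycle $\eta$ such that $\frac12\av{p\nabla\eta\nabla\phi}=\bE[\phi\,u\cdot b]$ for all $\phi\in L^2(\Q)$. Put $\psi=\sum_yp(0,y)\eta(y)$ and $\psi^*=\sum_xp(x,0)\eta(x)$. Then $\psi+\psi^*=-2u\cdot b$.

The variables $\nabla\eta(Y_i,Y_{i+1})-\psi(\o_i)$ are square-integrable martingale differences. The variables $-\nabla\eta(Y_i,Y_{i+1})-\psi^*(\o_{i+1})$ are such differences in reversed time. Adding both families over $i<k$ gives
$$2\sum_{i<k}u\cdot b(\o_i)+\psi^*(\o_0)-\psi^*(\o_k).$$
Also, $Y_k-\sum_{i<k}b(\o_i)$ is a martingale. Doob's inequality yields $\E^0[\max_{i\le k}|Y_i|^2]\le Ck$.

\medskip\noindent
{\it Step 3: the original chain.} Let $k(n)$ be the last $k$ with $T_k\le n$. Then $k(n)/n\to1/\bar\tau(0)$. By Step 2 and stationarity, $X_n-Y_{\lfloor n/\bar\tau(0)\rfloor}=o(\sqrt n)$ in probability.

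For a general initial state, the law of $\theta_{Y_0}\o$ is absolutely continuous with respect to $\Q$, because $Y_0$ takes countably many values. Convergence in probability survives an absolutely continuous change of measure. So does the central limit theorem for the sums of a stationary ergodic sequence, with the same limit \cite{Ea}. This proves Proposition \ref{p:clt} and (\ref{sigma}).\qed

\section{Proof of the Theorem}\label{s:proof}

Let $F\to0$ along a sequence such that $F/|F|\to u$. Let $b^F$ and $\tau^F$ be the mean displacement and the mean duration of a step from $0$. By (\ref{limits}), the Ces\`aro means of $\bE[f_k(0)b^F]$ and $\bE[f_k(0)\tau^F]$ converge to $\bar b(F)$ and $\bar\tau(F)$. So do their Abel means. We can therefore choose $\alpha=\alpha(F)\le|F|^2$ such that
\begin{equation}\label{abel}
\big|\bE[f(0)b^F]-\bar b(F)\big|+\big|\bE[f(0)\tau^F]-\bar\tau(F)\big|\le|F|^2 .
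\end{equation}
By (\ref{cont}) and Proposition \ref{p:walk}(ii), $\bar\tau(F)\to\bar\tau(0)$.

\medskip\noindent
{\it Step 1: the gradient of the density.} Let $\xi^F(y)=(f(y)-f(0))/|F|$. For local $\phi$, Lemma \ref{l:fisher} and the Cauchy--Schwarz inequality give
$$|\bE[\xi^F(y)\phi]|\le C|y|\,\bE\big[(f(y)+f(0))\phi^2\big]^{1/2}.$$
By (\ref{cont}), the upper limit of the right-hand side is at most $C|y|\|\phi\|_2$.

The space $L^2(\Q)$ is separable. So, along a subsequence, there are $\xi(y)\in L^2(\Q)$ such that $\bE[\xi^F(y)\phi]\to\bE[\xi(y)\phi]$ for all $y$ and all local $\phi$. This extends to quasi-local $\phi$, because $\bE|\xi^F(y)|\le C|y|$. Clearly $\xi$ is a centered cocycle.

By (\ref{res}), $(fp^F-f)(0)$ has $L^1$ norm $O(|F|^2)$. As $p$ is doubly stochastic, this variable equals
$$\sum_xp(x,0)(f(x)-f(0))+\sum_x(p^F-p)(x,0)f(x).$$
Multiply by $\phi/|F|$ with $\phi$ local, take expectations, and let $F\to0$. Using (\ref{cont}) for the second sum, we find
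$$\sum_xp(x,0)\xi(x)+\sum_xu\cdot\dot p(x,0)=0 .$$
By (\ref{first}), this is (\ref{cell}). Hence $\xi=\xi_u$, and the whole sequence converges.

\medskip\noindent
{\it Step 2: the mobility.} By (\ref{div}),
$$\bE[f(0)b^F]=\bE[f(0)(b^F-b)]+\av{j\,\nabla f}.$$
Using (\ref{abel}), (\ref{cont}) and Step 1, we get
\begin{equation}\label{mob}
\frac{\bar b(F)}{|F|}\longrightarrow M_0u:=\av{(u\cdot\dot p)\,y}+\av{j\,\nabla\xi_u}.
\end{equation}
The limit is linear in $u$. Thus $\ell$ is differentiable at $0$, with $M=M_0/\bar\tau(0)$.

By the definition of $j$, and then by (\ref{second}) and (\ref{energy}),
\begin{align*}
u\cdot M_0u&=\av{(u\cdot\dot p)(u\cdot y)}+\av{(u\cdot\dot p)\nabla\xi_u}-\av{p\,(u\cdot y)\nabla\xi_u}\\
&=\tfrac12\av{p\,(u\cdot y-\nabla\xi_u)^2}.
\end{align*}
Comparing with (\ref{sigma}) proves (\ref{einstein}).

\medskip\noindent
{\it Step 3: time reversal.} By Lemma \ref{l:corr} and (\ref{div}), formula (\ref{mob}) can be written in the Green--Kubo form
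\begin{equation}\label{gk}
w\cdot M_0u=\av{(u\cdot\dot p)(w\cdot y)}-\lim_{\eps\to0}\bE\big[(u\cdot b^*)\,(\eps+I-\Pi)^{-1}(w\cdot b)\big].
\end{equation}
By Proposition \ref{p:walk}(v), passing to $\hat P$ exchanges $\Pi$ with $\Pi^*$ and $b$ with $b^*$. It preserves $\bar\tau(0)$, and it replaces $\dot p(x,y)$ by $j(y,x)$.

So the second term in the formula for $u\cdot\hat M_0w$ is the same as in (\ref{gk}). The first term is
$$-\av{(w\cdot j)(u\cdot y)}=\av{p\,(w\cdot y)(u\cdot y)}-\av{(w\cdot\dot p)(u\cdot y)}=\av{(u\cdot\dot p)(w\cdot y)},$$
by polarization of (\ref{second}). Hence $\hat M=M^T$.\qed

\section{Inertia, magnetic fields and memory}\label{s:appl}

In the examples below, $q_t$ is the position of the particle, $X_n=\lfloor q_n\rfloor$, and $\o_x$ is the restriction of the medium to $x+[0,1)^d$. The radius of the first step is
$$r=\max\Big(r_0,\ \Big\lceil\sup_{t\le1}|q_t-X_0|\Big\rceil+d+1\Big).$$
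Assumptions 1 and 2 then hold. The radii also bound $|q_t-X_{\lfloor t\rfloor}|$, so the limit theorems pass from $X_n$ to $q_t$.

\subsection{Proof of Corollary \ref{c:lang}}

Fix any $F_0$. The internal state is $(q-X,v)$.

\medskip\noindent
{\it Lyapunov bounds.} Let $N_t=(1+|v_t|^2)^{1/2}$. By It\^o's formula, $dN\le(C-\kappa N)dt+d\mathcal M$, where $\mathcal M$ is a martingale with $d\langle\mathcal M\rangle\le C\,dt$. In particular there is no explosion. Integrate this inequality once as it stands and once with the factor $e^{\kappa(t-1)}$, and average the results:
$$N_1+\frac\kappa2\int_0^1N_t\,dt\le\vartheta_0N_0+C+\mathcal M',\qquad\vartheta_0=\frac{1+e^{-\kappa}}2<1 .$$
Here $\mathcal M'$ is the value of a continuous martingale whose bracket is bounded by a constant.

Take $W=e^N$ and $a=\kappa/2$. Then $PW\le CW^{\vartheta_0}$, with $C$ independent of $r_0$. This gives the first bound in (\ref{lyap}), with $\C=\{|v|\le K\}$ and $K$ large. Since $r\le r_0+C+\int_0^1N_t\,dt$, we also have
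\begin{equation}\label{l2}
\big\|e^{ar}W(v_1)\big\|_{L^2}\le Ce^{ar_0}W(v_0),
\end{equation}
which gives the second bound.

\medskip\noindent
{\it Boltzmann distribution.} Let $\mu=e^{-U(q)+F\cdot q-|v|^2/2}dq\,dv$. The measures $m_x$ are then local and smooth in $F$, with $m_x(W)\le C$ and $m_x(\C)\ge c$. Integration by parts shows that the adjoint of the generator in $L^2(\mu)$, after the change $v\to-v$, is the generator with $\Gamma^T$ in place of $\Gamma$. Neither process explodes. Hence $\mu$ is invariant, and the two dynamics are time reversals of each other.

\medskip\noindent
{\it Minorization.} We use the Harnack inequality of \cite{GIMV}, chained along curves as in \cite{AEP}. It applies to non-negative solutions of
$$\partial_t\varphi+v\cdot\nabla_q\varphi=\nabla_v\cdot(G\nabla_v\varphi)+H\cdot\nabla_v\varphi$$
in a bounded domain, with $G$ uniformly elliptic and $G,H$ bounded. Suppose $(t_1,z_1)$ is joined to a later point $(t_2,z_2)$ by a curve with $\dot q=v$ and bounded acceleration that stays away from the boundary. Then $\varphi(t_1,z_1)\le C\varphi(t_2,z_2)$. The constant depends only on these bounds, on the domain, on the distance to its boundary, and on $t_2-t_1$.

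Start from $\{0\}\times\C$. By the Lyapunov bounds, there is a fixed compact set $\mathcal K$ of phase space in which the process stays up to time $1/2$ with probability at least $1/2$. Choose a ball $O\supset\mathcal K$ of phase space so large that every point of $\mathcal K$ is joined, in time $1/2$ and by such a curve, to every point of $\{y\}\times\C$ with $|y|\le1$.

The density $\varphi$, relative to $\mu$, of the process killed on leaving $O$ solves an equation of the above form. At time $1/2$ it is at least $c$ somewhere in $\mathcal K$. So at time $1$ it is at least $c'$ on all the sets $\{y\}\times\C$. Choosing $r_0$ so large that paths in $O$ have radius $r_0$ proves (\ref{minor}).

\medskip\noindent
{\it Response.} By Girsanov's theorem, the path up to time $1$ under the force $F$ has density $\exp(F\cdot Z-\frac12F\cdot\langle Z\rangle F)$ with respect to the unforced path. Here $Z=\int_0^1(\Gamma+\Gamma^T)^{-1/2}dB$ has bounded bracket. This density equals $1+F\cdot Z+O(|F|^2)$ in $L^2$. Assumption 5 follows from (\ref{l2}) and the Cauchy--Schwarz inequality.

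The corollary now follows from Propositions \ref{p:lln} and \ref{p:clt} and Theorem \ref{main}.\qed

\subsection{A heat bath with memory}

Let $\gamma>0$. Let $U$ be as in Corollary \ref{c:lang}, with bounded Hessian. The generalized Langevin equation with memory kernel $e^{-\gamma t}$ has the Markovian form
\begin{equation}\label{gle}
dq=v\,dt,\qquad dv=(F-\nabla U(q)+w)\,dt,\qquad dw=-(v+\gamma w)\,dt+\sqrt{2\gamma}\,dB .
\end{equation}

\begin{corollary}
For (\ref{gle}), statements (i) and (ii) of Corollary \ref{c:lang} hold, and $\ell(F)=\frac12\Sigma F+o(|F|)$.
\end{corollary}

\begin{proof}
We use the variable $\bar w=w+F$. The force then appears only as a drift $\gamma F$ in the equation for $\bar w$, where Girsanov's theorem applies. The linear part of the drift of $(v,\bar w)$ has eigenvalues with negative real part, so it is strictly dissipative for some Euclidean norm $\|\cdot\|$. The Lyapunov bounds and Assumption 5 follow as above, with $N=(1+\|(v,\bar w)\|^2)^{1/2}$ and with $\C$ a large round ball in $(v,\bar w)$.

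The measure with density $\exp(-U+F\cdot q-|v|^2/2-|\bar w-F|^2/2)$ is invariant. The dynamics is its own time reversal under $v\to-v$.

It remains to prove (\ref{minor}). The system $(\bar w,v,q)$ is a chain with Lipschitz drift in the sense of \cite{DM}. By Theorem 1.1 there, for $t\le1$ its transition density from $z$ to $z'$ has upper and lower bounds of the form
$$C^{\pm1}t^{-9d/2}\exp\big(-C^{\mp1}|D_t(\Phi_tz-z')|^2\big).$$
Here $\Phi$ is the flow without noise, and $D_t$ multiplies $\bar w,v,q$ by $t^{-1/2},t^{-3/2},t^{-5/2}$. The constant $C$ is uniform over our class of coefficients.

The lower bound makes the density at time $1$ at least $c$ on the relevant compact sets. The flow is bi-Lipschitz. So the upper bound and the strong Markov property show that paths leaving a large enough ball of phase space contribute at most $c/2$. This gives (\ref{minor}) for large $r_0$.
\end{proof}

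\subsection{Reversible diffusions}

Finally, consider the model of \cite{GMP} with smooth coefficients. Its generator is
$$\tfrac12e^{2V-F\cdot q}\,{\rm div}\big(e^{-2V+F\cdot q}\,\mathbf a\nabla\cdot\big),$$
where $V$ is bounded and $\mathbf a$ is symmetric and uniformly elliptic. Take $\V=\C=[0,1)^d$, $W=1$ and $\mu=e^{-2V+F\cdot q}dq$. Assumption 4 follows from Aronson's estimates, as in Sections 4 and 5 of \cite{GMP}. Assumption 5 follows from Girsanov's theorem. The dynamics is its own time reversal. With $F=2\lambda e_1$, Theorem \ref{main} gives $\ell=\lambda\Sigma e_1+o(\lambda)$, which is the relation proved in \cite{GMP}.

\end{document}
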